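\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}

\title{Conservative noise prevents minimal mass blow-up for nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
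We consider the focusing mass-critical nonlinear Schr\"odinger equation on $\R^d$, $d\geq1$,
driven by a real potential that is white in time and smooth in space.
Su and Zhang constructed blow-up solutions with the ground state mass,
whose initial data depend on the future of the noise.
We prove that the It\^o equation has no such solutions:
if the noise is not constant in space, then every $H^1$ solution with at most the ground state mass
is almost surely global.
The noise may be arbitrarily weak and may act only on an arbitrarily small ball.
Conversely, under a bracket condition that finitely many modes can satisfy,
every $H^1$ datum of larger mass blows up in arbitrarily short time with positive probability.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the focusing mass-critical stochastic Schr\"odinger equation
\begin{equation}\label{SNLS}
 dX=i\Delta X\,dt+i|X|^{\frac4d}X\,dt-\frac12\sum_k\phi_k^2X\,dt+iX\,dW,
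 \qquad X(0)=X_0\in H^1(\R^d),
\end{equation}
taken in the sense of It\^o, where
$$W(t,x)=\sum_{k=1}^N\phi_k(x)B_k(t),\qquad N\leq\infty .$$
The functions $\phi_k$ are real, and the $B_k$ are independent Brownian motions on
$(\Omega,\mathscr F,\{\mathscr F_t\},\PP)$ whose increments after time $t$ are jointly independent of $\mathscr F_t$.

The last two terms in \eqref{SNLS} form a Stratonovich product.
The noise is therefore a random real potential, and it conserves the mass.
The equation models excitons subject to thermal fluctuations \cite{BCIR},
and the influence of such fluctuations on critical collapse has been discussed since \cite{RGBC}.

Without noise, the threshold for collapse is given by the ground state $Q$,
the positive radial $H^1$ solution of $\Delta Q-Q+Q^{1+4/d}=0$.
Solutions with $\|u_0\|_{L^2}<\|Q\|_{L^2}$ are global \cite{W}.
The inequality has to be strict, because
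\begin{equation}\label{ST}
 S_T(t,x)=(T-t)^{-\frac d2}Q\Big(\frac x{T-t}\Big)e^{\frac i{T-t}-\frac{i|x|^2}{4(T-t)}}
\end{equation}
is a solution with the mass of $Q$.
By Merle's theorem \cite{M}, it is the only blow-up solution of this mass up to symmetries.

For \eqref{SNLS}, the local theory is developed in \cite{BD03,BRZ16}.
De Bouard and Debussche \cite{BD05} showed that, for mass-supercritical powers and non-degenerate noise,
all nonzero smooth localized data blow up with positive probability.
They also gave a virial criterion for data of finite variance.
For the critical power, simulations indicate that noise can delay collapse \cite{DM},
and a finite dimensional model with damping and noise does not collapse \cite{AH}.
A large non-conservative noise acts as a damping and prevents blow-up with high probability \cite{BRZ17}.
On the other hand, log-log blow-up survives conservative noise when $d=1,2$ \cite{FSZ}.
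We refer to \cite{BRZ23,MR} for further results.

Our starting point is the work of Su and Zhang \cite{SZ}.
They proved that \eqref{SNLS} is globally well posed when $\|X_0\|_{L^2}<\|Q\|_{L^2}$ (see also \cite{MR}).
For $d=1,2$ and noise that is flat at the origin, they also constructed,
for almost every Brownian path, a solution with the mass of $Q$ that blows up like $S_T$.
This solution is built backwards from the singularity.
Its initial value depends on the future of the path,
so it solves the equation as a rough equation and not in the sense of It\^o.
This leaves open what happens at the threshold when the datum is chosen before the noise.

We show that the answer is the opposite of the deterministic one.
In every dimension, and for every noise that is not constant in space,
\emph{all solutions with $\|X_0\|_{L^2}=\|Q\|_{L^2}$ are almost surely global}.
Thus a conservative noise of arbitrarily small strength removes a singularity of the deterministic equation with probability one.
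We also prove a converse for every $H^1$ datum of larger mass.

The proof uses neither the linearized operator nor a classification of blow-up solutions.
It is based on the Casimir invariant $D$ of the pseudo-conformal symmetry.
At the threshold $D$ is nonnegative, and blow-up forces it to tend to zero.
Under the noise, $D$ behaves like a squared Bessel process of dimension at least one, run with a random clock.
Such a process may visit zero, but we show that it cannot do so at the moment when the clock stops.

\medskip
{\bf Notations.}
We write $\|\cdot\|$ for the $L^2$ norm and set
$$p=2+\tfrac4d,\quad f(u)=|u|^{\frac4d}u,\quad M=\|Q\|^2,\quad V_Q=\|xQ\|^2,\quad
E(u)=\tfrac12\|\na u\|^2-\tfrac1p\|u\|_{L^p}^p .$$
Let $\Sigma=\{u\in H^1:xu\in L^2\}$.
To $u\in H^1$ we attach $\rho=|u|^2$, $j=\operatorname{Im}(\bar u\na u)$, the momentum $P=\int j$,
and $v=j/\rho$, with $v=0$ where $\rho=0$.
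The scalar product and norm of $L^2(\rho\,dx;\R^d)$ are $\langle\cdot,\cdot\rangle_\rho$ and $\|\cdot\|_\rho$.
A dot denotes a time derivative. Finally,
$$\cL=\{x\mapsto c+bx:\ c\in\R^d,\ b\in\R\}.$$
This space of vector fields is invariant under translations and dilations of $x$.

\section{Formulation of main results}

\begin{definition}\label{def}
A maximal solution to \eqref{SNLS} consists of a stopping time $\tau>0$ and an adapted process $X$
with paths in $C([0,\tau);H^1)\cap L^p_{loc}([0,\tau);W^{1,p})$,
such that \eqref{SNLS} holds in $H^{-1}$ on $[0,\tau)$,
and $\limsup_{t\uparrow\tau}\|\na X(t)\|=\infty$ almost surely on $\{\tau<\infty\}$.
\end{definition}

In the setting of \cite{SZ}, where $N<\infty$ and $|x|^2\partial^\nu\phi_k\to0$ at infinity for $\nu\neq0$,
a unique maximal solution exists in every dimension \cite{BRZ16}.
See \cite{BD03} for infinite dimensional noise.
Our results apply to any maximal solution, and they use neither uniqueness nor decay of the $\phi_k$.

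We shall use the following assumptions.
\begin{enumerate}
\item[(H0)] ({\it Smoothness}) $\sum_k\|\phi_k\|_{C_b^m}<\infty$ for every $m\geq0$.
\item[(H1)] ({\it Spatial dependence}) At least one $\phi_k$ is not constant.
\end{enumerate}

The main result is the following.

\begin{theorem}\label{Thm-main}
Let $d\geq1$, and assume {\rm(H0)} and {\rm(H1)}.
Let $X_0$ be an $\mathscr F_0$-measurable $H^1$ datum with $\|X_0\|\leq\|Q\|$.
Then every maximal solution to \eqref{SNLS} satisfies $\tau=\infty$ almost surely.
\end{theorem}

\begin{remark}
$(i)$ Assumption {\rm(H1)} is necessary. If all $\phi_k$ are constant, then $e^{iW}S_T$ solves \eqref{SNLS}.

$(ii)$ A single Brownian motion suffices, and $\phi_1$ may be a small bump far from the point of collapse.
The noise then touches only the exponentially small tail of the solution.

$(iii)$ The anticipation in \cite{SZ} cannot be avoided.
Unless the noise vanishes, the data constructed there give global solutions when they are evolved with an independent copy of it.

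$(iv)$ By Proposition \ref{Prop-regime} below, for any noise and any mass larger than $M$,
some data of that mass blow up with positive probability.
Under {\rm(H1)} the set of blow-up masses is therefore the open half-line $(M,\infty)$.
\end{remark}

For the converse we need a bracket condition, modelled on the saturation property of \cite{DN}.
For real functions in $C_b^\infty$, write $\psi_n\rightsquigarrow\psi$ if
$\psi_n\to\psi$ and $\na\psi_n\to\na\psi$ pointwise, and $\sup_n\|\na\psi_n\|_{L^\infty}<\infty$.
Let $\mathcal C$ be the smallest convex cone in $C_b^\infty(\R^d;\R)$ that contains all $\pm\phi_k$,
is closed under $\rightsquigarrow$, and contains $-|\na\psi|^2$ whenever it contains $\pm\psi$.
\begin{enumerate}
\item[(H2)] ({\it Saturation}) $\mathcal C=C_b^\infty(\R^d;\R)$.
\end{enumerate}
This holds if every function in $C_c^\infty$ is a $C^1_b$ limit of linear combinations of the $\phi_k$.
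The Appendix gives an example with finitely many Schwartz functions.

\begin{theorem}\label{Thm-converse}
Let $d\geq1$, assume {\rm(H0)} and {\rm(H2)}, and let $X_0\in H^1$ be deterministic.
For every maximal solution to \eqref{SNLS}, the following are equivalent:
$$(a)\ \ \|X_0\|>\|Q\|;\qquad (b)\ \ \PP(\tau<\infty)>0;\qquad (c)\ \ \PP(\tau<T)>0\ \text{ for all }T>0.$$
\end{theorem}

\begin{remark}
The implication $(a)\Rightarrow(c)$ is the mass-critical counterpart of \cite[Theorem 5.1]{BD05}.
That theorem concerns $d\leq3$, noise with dense range, and data with $X_0\in H^2$ and $|x|^2X_0\in L^2$.
Here the variance may be infinite and the noise may be finite dimensional.
\end{remark}

Let us outline the proof of Theorem \ref{Thm-main}.
The invariant $D$, which we call the conformal defect, satisfies
$$dD=a\,dt+d\mathfrak m,\qquad d\langle\mathfrak m\rangle\leq4aD\,dt,$$
where $\mathfrak m$ is a local martingale and the rate $a$ measures the distance of the fields $\na\phi_k$ from $\cL$.
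On the blow-up event we show that $D\to0$ and that the rescaled density converges to $Q^2$ in the Wasserstein distance.
This allows us to build an \emph{adapted} forecast $\Gamma$ of the remaining clock $\int_t^\tau a$.
A solution of the backward Bessel equation, evaluated at $(D,\Gamma)$, is then almost a supermartingale,
and it bounds $D+\Gamma$ from below.
If the noise has finite order at the blow-up point, the bound is a positive constant, although $D+\Gamma\to0$.
If the noise is flat there, the bound is a power of $\tau-t$, although all quantities decay faster than every power.

Section \ref{Sec-Pre} collects the preliminaries.
Section \ref{Sec-Profile} describes a hypothetical minimal mass blow-up, and Section \ref{Sec-Lower} rules it out.
Section \ref{Sec-Above} treats masses above the threshold and is not needed for Theorem \ref{Thm-main}.
The proofs are assembled in Section \ref{Sec-Proof}, and two technical points are left to the Appendix.

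\section{Preliminaries}\label{Sec-Pre}

Assumption (H0) is in force throughout. It makes all sums over $k$ convergent.

\subsection{Variational properties of the ground state}

The function $Q$ is smooth, radially decreasing and exponentially decaying, and $|\na Q|\leq CQ$.
The sharp Gagliardo--Nirenberg inequality \cite{W} reads
\begin{equation}\label{GN}
 E(u)\geq\tfrac12\big(1-(\|u\|^2/M)^{2/d}\big)\|\na u\|^2,\qquad u\in H^1.
\end{equation}
We use the following compactness property, see \cite{HK}.

\begin{lemma}\label{Lem-HK}
Let $(u_n)$ be bounded in $H^1$, with $\|\na u_n\|=\|\na Q\|$ and $\limsup E(u_n)\leq0$.
Along a subsequence, suitable translates of $u_n$ converge weakly in $H^1$ to a function of mass at least $M$.
If moreover $\|u_n\|^2=M$, then suitable translates converge strongly in $H^1$ to $e^{i\theta}Q$ for some $\theta\in\R$.
\end{lemma}

\subsection{Evolution formulas}

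For a real vector field $\xi$, set
$$\mathcal M_\xi(u)=2\operatorname{Re}\sum_{l,m}\int\partial_l\xi_m\,\partial_lu\,\partial_m\bar u
 -\frac12\int(\Delta\dv\xi)|u|^2-\frac2{d+2}\int(\dv\xi)|u|^p .$$
Note that $\mathcal M_x=4E$.
A maximal solution conserves its mass.
For bounded Lipschitz $\psi$ and for $\xi\in C_b^3$, it satisfies on $[0,\tau)$
\begin{align}
 \frac d{dt}\int\psi\rho&=2\int\na\psi\cdot j,\label{d-rho}\\
 d\int\xi\cdot j&=\mathcal M_\xi(X)\,dt+\sum_k\langle\xi,\na\phi_k\rangle_\rho\,dB_k,\label{d-j}\\
 dE&=\frac12\sum_k\|\na\phi_k\|_\rho^2\,dt+\sum_k\langle v,\na\phi_k\rangle_\rho\,dB_k.\label{d-E}
\end{align}
These standard identities follow from It\^o's formula after mollification,
see \cite{BD03,BRZ16} and \cite[Section 3]{BD05}.
If $X_0\in\Sigma$, truncating the weights shows that $X$ stays in $\Sigma$,
and that \eqref{d-rho} and \eqref{d-j} hold for quadratic $\psi$ and affine $\xi$.

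\subsection{Two lemmas on semimartingales}

Processes on $[0,\tau)$ are localized by the times $n\wedge\inf\{t:\|X(t)\|_{H^1}\geq n\}$.
On $\{\tau<\infty\}$ we put
$$s=\tau-t .$$
Here and in Sections \ref{Sec-Profile} and \ref{Sec-Lower},
the symbols $\lesssim$ and $O(\cdot)$ refer to $t$ close to $\tau$, and the implicit constants may be random.

\begin{lemma}\label{Lem-Holder}
Let $dZ=b\,dt+\sum_k\sigma_kdB_k$ on $[0,\tau)$.
Almost surely on $\{\tau<\infty\}$, the following holds for all $\alpha,\beta\geq0$.
If $|b|\lesssim s^\alpha$ and $|\sigma|_{\ell^2}\lesssim s^\beta$, then $Z(\tau-)$ exists in $\R$ and
$$|Z(t)-Z(\tau-)|\lesssim s^{\alpha+1}+s^{\beta+\frac13}.$$
\end{lemma}

{\bf Proof.}
The martingale part is a Brownian motion evaluated at $\int_0^t|\sigma|^2$,
and $\int_t^\tau|\sigma|^2\lesssim s^{2\beta+1}$.
Brownian paths are locally H\"older continuous of order $(\beta+\frac13)/(2\beta+1)<\frac12$.
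\eop

The next lemma is where adaptedness excludes blow-up.

\begin{lemma}\label{Lem-Bessel}
Let $Y\geq0$ and $\Gamma>0$ be continuous adapted processes on $[0,\tau)$ such that
$$dY=(a+e_1)\,dt+d\mathfrak m,\qquad d\Gamma=(-a+e_2)\,dt,\qquad d\langle\mathfrak m\rangle\leq4aY\,dt .$$
Here $\mathfrak m$ is a continuous local martingale,
and $a\geq0$, $e_1$, $e_2$ are progressively measurable and locally integrable.
Then there are a universal constant $C$ and a random $c>0$ such that, almost surely,
$$Y(t)+\Gamma(t)\geq c\exp\Big(-C\int_0^t\frac{|e_1|+|e_2|}{Y+\Gamma}\Big),\qquad 0\leq t<\tau .$$
\end{lemma}

{\bf Proof.}
For $y\geq0$ and $\gamma>0$, let
$$\Psi(y,\gamma)=\int_0^\infty\eta^{-\frac34}K_\eta(y,\gamma)\,d\eta,\qquad
K_\eta=(1+2\eta\gamma)^{-\frac12}\exp\Big(-\frac{\eta y}{1+2\eta\gamma}\Big).$$
Each $K_\eta$, and hence $\Psi$, solves $\Psi_\gamma=\Psi_y+2y\Psi_{yy}$.
The substitution $\xi=2\eta\gamma/(1+2\eta\gamma)$ gives
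$$\Psi=(2\gamma)^{-\frac14}\int_0^1\big(\xi(1-\xi)\big)^{-\frac34}e^{-\xi y/(2\gamma)}\,d\xi .$$
Thus $(-1)^m\partial_y^m\Psi$ is positive and comparable to $(y+\gamma)^{-m-1/4}$ for $m=0,1,2$.
In particular, $|\Psi_y|+|\Psi_\gamma|\leq C\Psi/(y+\gamma)$.
Since $\Psi_{yy}\geq0$, the drift of $\Psi(Y,\Gamma)$ is at most
$$(a+e_1)\Psi_y+2aY\Psi_{yy}+(e_2-a)\Psi_\gamma=e_1\Psi_y+e_2\Psi_\gamma\leq C\,\frac{|e_1|+|e_2|}{Y+\Gamma}\,\Psi .$$
Hence $\Psi(Y,\Gamma)\exp\big(-C\int_0^t(|e_1|+|e_2|)/(Y+\Gamma)\big)$ is a nonnegative local supermartingale.
By the maximal inequality, applied conditionally on $\mathscr F_0$, it is almost surely bounded on $[0,\tau)$.
As $\Psi$ is comparable to $(y+\gamma)^{-1/4}$, the lemma follows.
\eop

\section{Geometrical parameters and blow-up profile}\label{Sec-Profile}

In this section and the next, $\|X_0\|^2\leq M$.
Since $|\na u|^2=|\na|u||^2+\rho|v|^2$, inequality \eqref{GN} gives
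\begin{equation}\label{Banica}
 2E(X)=2E(|X|)+\|v\|_\rho^2,\qquad E(|X|)\geq0 .
\end{equation}
This is a form of Banica's inequality \cite{Ba}.

\subsection{Concentration at a point}

Once the energy is known to be bounded, the following argument is that of \cite{M,Ba,HK}.

\begin{lemma}\label{Lem-point}
Almost surely on $\{\tau<\infty\}$, we have $\|X_0\|^2=M$ and $X_0\in\Sigma$,
and there is $x_*\in\R^d$ such that $\int|x-x_*|^2\rho(t)\lesssim s^2$.
\end{lemma}

{\bf Proof.}
By \eqref{d-E} and \eqref{Banica}, $E$ has bounded drift, and its diffusion coefficient is at most $C\sqrt E$.
So $\log(1+E)$ has bounded coefficients, and Lemma \ref{Lem-Holder} shows that $E$ is bounded on $[0,\tau)$.
By \eqref{GN}, blow-up then requires $\|X_0\|^2=M$.

Take $t_n\uparrow\tau$ with $\|\na X(t_n)\|\to\infty$.
After rescaling and passing to a subsequence,
Lemma \ref{Lem-HK} gives points $x_n$ such that $\rho(t_n,\cdot+x_n)\to M\delta_0$ narrowly.
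Fix $R>0$ and let $\psi_n=\min(|x-x_n|,R)$, so that $\|\psi_nX(t_n)\|\to0$.
By \eqref{d-rho}, the function $t\mapsto\|\psi_nX(t)\|$ is Lipschitz with constant $K=2\sup_t\|v\|_\rho<\infty$.
Therefore
$$\limsup_n\|\psi_nX(t)\|\leq K(\tau-t),\qquad 0\leq t<\tau .$$
If $(x_n)$ were unbounded, the left-hand side would equal $R\sqrt M$, which is impossible for large $R$.
So we may assume that $x_n\to x_*$.
Letting $R\to\infty$ gives $\|(x-x_*)X(t)\|\leq K(\tau-t)$ on $[0,\tau)$.
\eop

The event $\{X_0\in\Sigma,\ \|X_0\|^2=M\}$ belongs to $\mathscr F_0$.
After conditioning on it, we assume from now on that it has probability one.

\subsection{The conformal defect}

Define the adapted processes
$$z=\frac1M\int x\rho,\quad V=\int|x-z|^2\rho,\quad G=\int(x-z)\cdot j,\quad H=2E-\frac{|P|^2}M,$$
and
$$\la=(V/V_Q)^{1/2},\qquad D=VH-G^2 .$$
In $L^2(\rho\,dx;\R^d)$, let $\Pi_0$ and $\Pi$ be the projections onto the orthogonal complements
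of the constant fields and of $\cL$, respectively.
Thus $\Pi\xi=\Pi_0\xi-V^{-1}\langle\xi,x-z\rangle_\rho(x-z)$.
By \eqref{Banica},
\begin{equation}\label{HD}
 H=2E(|X|)+\|\Pi_0v\|_\rho^2,\qquad D=V\big(2E(|X|)+\|\Pi v\|_\rho^2\big)\geq0 .
\end{equation}
Formulas \eqref{d-rho}--\eqref{d-E} give $\dot z=2P/M$, $\dot V=4G$, $dP=\sum_k(\int\rho\na\phi_k)dB_k$, and
\begin{align}
 dG&=2H\,dt+\sum_k\langle x-z,\Pi_0\na\phi_k\rangle_\rho\,dB_k,\label{dG}\\
 dH&=\sum_k\|\Pi_0\na\phi_k\|_\rho^2\,dt+2\sum_k\langle\Pi_0v,\Pi_0\na\phi_k\rangle_\rho\,dB_k.\label{dH}
\end{align}
In $dD=V\,dH+4GH\,dt-2G\,dG-d\langle G\rangle$, the terms $GH\,dt$ cancel. We obtain
\begin{equation}\label{dD}
 dD=a\,dt+d\mathfrak m,\qquad a=V\sum_k\|\Pi\na\phi_k\|_\rho^2,\qquad
 d\mathfrak m=2V\sum_k\langle\Pi v,\Pi\na\phi_k\rangle_\rho\,dB_k .
\end{equation}
By \eqref{HD} and the Cauchy--Schwarz inequality,
\begin{equation}\label{QV}
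 d\langle\mathfrak m\rangle\leq4aD\,dt .
\end{equation}
We also record that
\begin{equation}\label{Pi0}
 \|\Pi\na\phi_k\|_\rho\leq\|\Pi_0\na\phi_k\|_\rho\leq\|\na\phi_k-\na\phi_k(z)\|_\rho\leq\|\na^2\phi_k\|_{L^\infty}\sqrt V .
\end{equation}

\begin{proposition}\label{Prop-param}
Almost surely on $\{\tau<\infty\}$, there are $\ell>0$ and $y_*\in\R^d$ such that
\begin{equation}\label{param}
 \la=\ell s\,(1+O(s^{\frac43})),\quad \dot\la=-\ell+O(s^{\frac43}),\quad
 z=x_*+\la y_*+O(s^{\frac43}),\quad |\dot z|\lesssim1 .
\end{equation}
Moreover, $D(\tau-)=0$ and $a\lesssim s^4$, and for every $\kappa>0$,
\begin{equation}\label{a-to-D}
 a\lesssim s^{2\kappa}\quad\Longrightarrow\quad D\lesssim s^{2\kappa}.
\end{equation}
\end{proposition}

{\bf Proof.}
By \eqref{HD}, \eqref{dH}, \eqref{Pi0} and $G^2\leq VH$,
the drift and the diffusion coefficient of $H+V$ are bounded by $C(H+V)$.
So $\log(H+V)$ has a finite limit at $\tau$, by Lemma \ref{Lem-Holder}.
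Lemma \ref{Lem-point} gives $V\lesssim s^2$ and $z\to x_*$.
Hence $H\to H_*\in(0,\infty)$, while $G\to0$ and $D\to0$.
Also $a\lesssim V^2\lesssim s^4$.

Apply Lemma \ref{Lem-Holder} to $P$, $H$ and $G-2\int_0^tH$.
Their diffusion coefficients are $O(1)$, $O(s)$ and $O(s^2)$, so
$$P=P(\tau-)+O(s^{\frac13}),\qquad H=H_*+O(s^{\frac43}),\qquad G=-2H_*s+O(s^{\frac73}).$$
Integrating $\dot V=4G$ and $\dot z=2P/M$ from $\tau$ gives \eqref{param}, with $\ell^2=4H_*/V_Q$.

Finally, suppose that $a\lesssim s^{2\kappa}$ and $D\lesssim s^{2\beta}$ with $0\leq\beta\leq\kappa$.
By \eqref{dD}, \eqref{QV} and Lemma \ref{Lem-Holder},
$D\lesssim s^{2\kappa+1}+s^{\kappa+\beta+1/3}\lesssim s^{2\beta+1/3}$.
Starting from $\beta=0$, we reach \eqref{a-to-D} in finitely many steps.
\eop

\subsection{Convergence of the profile}

Let $\mu_t$ be the image of $\rho(t)\,dx$ under $x\mapsto y=(x-z)/\la$.
Like $Q^2dy$, it has mass $M$, mean zero and second moment $V_Q$.
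Let ${\rm d}_2$ be the quadratic Wasserstein distance between measures of mass $M$, and put
$$h(t)={\rm d}_2(\mu_t,Q^2dy),\qquad U=\la^2h .$$

\begin{proposition}\label{Prop-profile}
The adapted process $h$ is locally Lipschitz on $[0,\tau)$, and
\begin{equation}\label{hdot}
 |\dot h|\leq C\la^{-2}\sqrt D .
\end{equation}
Almost surely on $\{\tau<\infty\}$, we have $h(\tau-)=0$.
\end{proposition}

{\bf Proof.}
By \eqref{d-rho}, $\mu_t$ solves the continuity equation with velocity
$$\la^{-1}\Big(2v-\dot z-\frac{\dot\la}\la(x-z)\Big)=\frac2\la\,\Pi v,$$
because $\dot z=2P/M$ and $\dot\la/\la=2G/V$.
The ${\rm d}_2$-speed of such a curve is at most the $L^2(\mu_t)$ norm of its velocity \cite[Theorem 8.3.1]{AGS}.
By \eqref{HD}, the speed is thus at most $C\la^{-2}\sqrt D$, which proves \eqref{hdot}.

On $\{\tau<\infty\}$ we have $D\lesssim s^4$, so the speed is bounded.
Hence $\mu_t$ converges in ${\rm d}_2$ to a measure $\mu_*$ with mean zero and second moment $V_Q$.
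To identify it, write $\mu_t=w_t^2dy$ with $w_t\geq0$. By \eqref{HD},
$$0\leq E(w_t)=\la^2E(|X|)\leq D/(2V_Q)\to0 .$$
The uncertainty principle shows that $r_t=\|\na Q\|/\|\na w_t\|$ is bounded.
So Lemma \ref{Lem-HK} applies to $r_t^{d/2}w_t(r_t\,\cdot)$.
Along a sequence $t\uparrow\tau$ we find points $y_t$ such that
$$w_t^2-r_t^{-d}Q^2\big((\cdot-y_t)/r_t\big)\to0\quad\text{in }L^1 .$$
The points $y_t$ are bounded, by tightness.
Therefore $\mu_*$ is either a Dirac mass or a translated and dilated copy of $Q^2dy$.
Its first two moments force $\mu_*=Q^2dy$.
\eop

\section{Lower bounds of the conformal defect}\label{Sec-Lower}

\subsection{The rate of the clock}

Replacing $\mu_t$ by $Q^2dy$ in the definition of $a$ leads to the smooth deterministic function
\begin{equation}\label{q}
 q(r,z)=V_Q\,r^2\sum_k\min_{\xi\in\cL}\int|\na\phi_k(z+ry)-\xi(y)|^2Q^2(y)\,dy,\qquad r>0,\ z\in\R^d .
\end{equation}
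When no argument is shown, $q$ stands for $q(\la(t),z(t))$.

\begin{lemma}\label{Lem-aq}
On $[0,\tau)$ we have
\begin{equation}\label{aq}
 |\sqrt a-\sqrt q|\leq CU .
\end{equation}
Almost surely on $\{\tau<\infty\}$, if $q\lesssim s^{2\nu}$ for an integer $\nu\geq2$,
then $D\lesssim s^{2\nu}$ and $U\lesssim s^{\nu+1}$.
\end{lemma}

{\bf Proof.}
Let $\mu$ be either $\mu_t$ or $Q^2dy$,
and let $c+by$ be the projection of $\na\phi_k(z+\la y)$ onto $\cL$ in $L^2(\mu)$. Then
$$|b|=V_Q^{-1}\Big|\int y\cdot\big(\na\phi_k(z+\la y)-\na\phi_k(z)\big)d\mu\Big|\leq\la\|\na^2\phi_k\|_{L^\infty}.$$
So $\na\phi_k(z+\la y)-c-by$ is Lipschitz with constant $2\la\|\na^2\phi_k\|_{L^\infty}$.
By means of an optimal coupling, its $L^2$ norms for the two measures differ by at most $2\la\|\na^2\phi_k\|_{L^\infty}h$.
The same then holds for the two distances from $\na\phi_k(z+\la\,\cdot)$ to $\cL$.
Multiplying by $\sqrt V$ and taking the $\ell^2$ norm in $k$ gives \eqref{aq}.

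Suppose that $a\lesssim s^{2\kappa}$ for an integer $\kappa\geq2$, as is the case for $\kappa=2$.
Then $D\lesssim s^{2\kappa}$ by \eqref{a-to-D}.
Integrating \eqref{hdot} from $\tau$ gives $h\lesssim s^{\kappa-1}$, that is, $U\lesssim s^{\kappa+1}$.
By \eqref{aq}, $\sqrt a\lesssim s^\nu+s^{\kappa+1}$.
The second assertion follows by induction on $\kappa$.
\eop

On $\{\tau<\infty\}$, let $T_{k,n}$ be the homogeneous part of degree $n$ of the Taylor series of $\na\phi_k$ at $x_*$.
The \emph{order of the noise} at $x_*$ is
$$n_*=\inf\{n\geq1:\ T_{k,n}\notin\cL\text{ for some }k\}\in\{1,2,\dots,\infty\}.$$
For each finite $n\leq n_*$, Taylor's formula and \eqref{param} give, modulo $\cL$,
$$\na\phi_k(z+\la y)=\la^nT_{k,n}(y+y_*)+O\big(\|\phi_k\|_{C_b^{n+2}}\,s^{n+\frac13}(1+|y|)^{n+1}\big).$$
Since $\cL$ is translation invariant, it follows that
\begin{equation}\label{q-asym}
 \sqrt q=c_ns^{n+1}+O(s^{n+\frac43}),\qquad\text{where }c_n=0\text{ if }n<n_*,\text{ and }c_n>0\text{ if }n=n_* .
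\end{equation}

\subsection{Noise of finite order}

\begin{proposition}\label{Prop-finite}
$\PP(\tau<\infty,\ n_*<\infty)=0$.
\end{proposition}

{\bf Proof.}
Fix an integer $\nu\geq2$. On the whole probability space, define the positive adapted process
$$\Gamma(t)=\frac{\la(t)^{2\nu+2}}{2\nu+1}\Big(1+\int_0^ta\,\la^{-2\nu-2}\Big),\qquad t<\tau .$$
By \eqref{dD} and \eqref{QV}, Lemma \ref{Lem-Bessel} applies with $Y=D$, $e_1=0$ and $e_2=\dot\Gamma+a$.

We now evaluate these quantities on the event $\{\tau<\infty,\ n_*=\nu-1\}$.
By \eqref{q-asym} and Lemma \ref{Lem-aq}, $a=\alpha s^{2\nu}(1+O(s^{1/3}))$ for some $\alpha>0$.
Then \eqref{param} gives
$$\Gamma=\frac{\alpha s^{2\nu+1}}{2\nu+1}\big(1+O(s^{\frac13})\big),\qquad
\dot\Gamma=\frac a{2\nu+1}+(2\nu+2)\frac{\dot\la}\la\Gamma=-\alpha s^{2\nu}\big(1+O(s^{\frac13})\big).$$
Thus $|e_2|/\Gamma\lesssim s^{-2/3}$, which is integrable up to $\tau$.
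Lemma \ref{Lem-Bessel} yields $\inf_{t<\tau}(D+\Gamma)>0$, whereas $D+\Gamma\to0$.
So the event is null, and it remains to take the union over $\nu$.
\eop

\subsection{Flat noise}

When $n_*=\infty$, the rate $q$ has no leading term and may decay very irregularly.
The following properties take the place of \eqref{q-asym}.

\begin{lemma}\label{Lem-q}
The function $r\mapsto r^dq(r,z)$ is nondecreasing, and $|\na_zq(r,z)|\leq Cq(r,z)/r$.
Under {\rm(H1)}, $q$ is positive, and $q(r,z)\geq e^{-C_R/r}$ for $r\leq1$ and $|z|\leq R$.
\end{lemma}

{\bf Proof.}
A change of variables gives
$$r^dq(r,z)=V_Q\,r^2\sum_k\min_{\xi\in\cL}\int|\na\phi_k(x)-\xi(x)|^2\,Q^2\Big(\frac{x-z}r\Big)dx .$$
The weight increases with $r$.
Since $|\na Q|\leq CQ$, it changes at most by a factor $e^{C|z-z'|/r}$ when $z$ is replaced by $z'$.
This proves the first two claims.

A bounded function whose gradient lies in $\cL$ is constant.
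By (H1), there are therefore an index $k$ and a ball on which $\na\phi_k$ has positive $L^2$ distance from $\cL$.
For $|z|\leq R$, the weight is at least $Q(0)^2e^{-C_R/r}$ on this ball. The last claim follows.
\eop

\begin{proposition}\label{Prop-flat}
Under {\rm(H1)}, $\PP(\tau<\infty,\ n_*=\infty)=0$.
\end{proposition}

{\bf Proof.}
{\it $(i)$ The forecast.} Let
$$I(\la,z)=\la^{-d-1}\int_0^\la r^{d+1}q(r,z)\,dr .$$
Since $r^dq$ is nondecreasing, $\int_0^\la r^dq\,dr\leq2\la^{-1}\int_0^\la r^{d+1}q\,dr$.
Hence Lemma \ref{Lem-q} gives
\begin{equation}\label{I}
 \partial_\la I=q-\frac{(d+1)I}\la,\qquad |\na_zI|\leq\frac{CI}\la,\qquad 0<I\leq\la q .
\end{equation}
On the whole probability space, define the adapted processes
$$\theta=\la\Big(1+\int_0^t\la^{-2}\Big),\qquad \Gamma=\theta\,I(\la,z),\qquad Y=D+U^2 .$$
Lemma \ref{Lem-Bessel} applies with $e_1=2U\dot U$ and $e_2=\dot\Gamma+a$.

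{\it $(ii)$ Estimates of the errors.}
We work on $\{\tau<\infty\}$.
By \eqref{param}, $\theta=\ell^{-1}+O(s)$.
So $\theta\dot\la=-1+O(s)$ and $\dot\theta=(1+\theta\dot\la)/\la=O(1)$.
Together with \eqref{I}, this gives
\begin{equation}\label{Gdot}
 \dot\Gamma=-q+O(sq+\Gamma/s).
\end{equation}
By \eqref{hdot}, $|\dot U|\lesssim U/s+\sqrt D$.
By \eqref{aq}, $|a-q|\lesssim U\sqrt q+U^2$.
Since $2U\sqrt\Gamma\leq Y+\Gamma$, we obtain
\begin{equation}\label{errors}
 \frac{|e_1|+|e_2|}{Y+\Gamma}\lesssim\frac1s+\frac{sq}\Gamma+\Big(\frac q\Gamma\Big)^{\frac12}.
\end{equation}
For small $s$, \eqref{Gdot} implies $q/\Gamma\leq-2\frac d{dt}\log\Gamma+O(1/s)$.
Moreover, $\log(1/\Gamma)\lesssim1/s$ by Lemma \ref{Lem-q}. Hence
$$\int_{\tau-2s}^{\tau-s}\frac q\Gamma\lesssim\frac1s .$$
By the Cauchy--Schwarz inequality, the right-hand side of \eqref{errors} thus has a bounded integral
over each interval $[\tau-2s,\tau-s]$.
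Its integral up to time $t$ is therefore $O(\log(1/s))$.
Lemma \ref{Lem-Bessel} now yields a random $K<\infty$ such that
\begin{equation}\label{poly}
 D+U^2+\Gamma\gtrsim s^K .
\end{equation}

{\it $(iii)$ Conclusion.}
If $n_*=\infty$, then $q$ decays faster than every power of $s$, by \eqref{q-asym}.
So do $D$ and $U$, by Lemma \ref{Lem-aq}, and so does $\Gamma$, by \eqref{I}.
This contradicts \eqref{poly}.
\eop

\section{Blow-up above the threshold}\label{Sec-Above}

Fix $M_0>M$, and give $\mathbb S=\{u\in H^1:\|u\|^2=M_0\}$ the $H^1$ topology.
Constants in this section are deterministic and may depend on $d$, $M_0$ and the noise.

\subsection{A stable blow-up regime}

\begin{proposition}\label{Prop-regime}
For every $T>0$ there is an open set $\mathcal O\subset\mathbb S$, containing a nonnegative function,
such that every maximal solution satisfies $\PP(\tau\leq T\,|\,\mathscr F_0)\geq\frac12$ on $\{X_0\in\mathcal O\}$.
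\end{proposition}

The variance may be infinite, and \eqref{Banica} no longer controls the martingale part of the energy.
We deal with both problems by summing localized virial identities, of the kind used in \cite{OT}, over all centers and scales.
See also \cite{Y} for an averaged virial argument without symmetry for the deterministic cubic equation on $\R^3$.

For $\zeta\in C_c^\infty$, put $\Phi_\zeta=\int\zeta\rho$ and $\cD_\zeta=2\mathcal M_{\na\zeta}$.
By \eqref{d-rho} and \eqref{d-j},
\begin{equation}\label{virial}
 \dot\Phi_\zeta=2\int\na\zeta\cdot j,\qquad
 d\dot\Phi_\zeta=\cD_\zeta\,dt+2\sum_k\langle\na\zeta,\na\phi_k\rangle_\rho\,dB_k .
\end{equation}
Let $\chi=\Theta_0(1-|x|^2)$, where $\Theta_0$ is smooth and convex,
$\Theta_0(t)=t$ for $t\geq\frac34$, and $\Theta_0(t)=0$ for $t\leq-3$.
Then $\chi$ is radially nonincreasing, equals $1-|x|^2$ for $|x|\leq\frac12$, vanishes for $|x|\geq2$,
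and satisfies $\na^2\chi\geq-2\,{\rm Id}$.
We use the index $(y,\ell)$ for $\zeta=\chi_{y,\ell}=\chi((\cdot-y)/\ell)$.
Comparing $\na^2\chi$ with $-2\,{\rm Id}$ gives
\begin{equation}\label{Dlow}
 \ell^2\cD_{y,\ell}\geq-16E+8\int_{|x-y|>2\ell}|\na u|^2-C\int_{|x-y|>\ell/2}|u|^p
 -\frac C{\ell^2}\int_{\ell/2<|x-y|<2\ell}|u|^2 .
\end{equation}
With the convex function $\Theta(t)=(t-0.99M)_+^3$, define
$$\cF(u)=\int_0^1\!\!\int_{\R^d}\Theta(\Phi_{y,\ell})\,\ell^{3-d}\,dy\,d\ell,\qquad
\mathcal J(u)=\int_0^1\!\!\int_{\R^d}\Theta'(\Phi_{y,\ell})\,\cD_{y,\ell}\,\ell^{3-d}\,dy\,d\ell .$$
Since $\Theta(t)+\Theta'(t)\leq Ct$ on $[0,M_0]$, we have on $\mathbb S$
\begin{equation}\label{Fbound}
 0\leq\cF\leq C,\qquad\int\Theta'(\Phi_{y,\ell})\,dy\leq C\ell^d .
\end{equation}

Next let $L\geq8d$. Fix $\zeta_*\in C_c^\infty$ with $0\leq\zeta_*\leq1$ and $\zeta_*=1$ on $B(0,10)$.
Let $\mathcal Z$ consist of $\zeta_0=\zeta_*(\cdot/L)$, of $\chi_{0,L}$,
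and of the functions $\chi_{b,L}$ with $b\in\frac L{2d}\mathbb Z^d$ and $|b|\geq4L$. Put
$$\mathfrak d(u)=\max\big\{|\Phi_{\zeta_0}-M|,\ |\Phi_{0,L}-M|,\ \sup\nolimits_b\Phi_{b,L}\big\},$$
$$\cN(u)=1+|E(u)|+\min_{|x_0|\leq L/4}\int\min(|x-x_0|,1)^2\big(|\na u|^2+|u|^p\big).$$
For $\zeta\in\mathcal Z$, the Hessian $\na^2\zeta$ is a constant multiple of the identity on $B(0,L/2)$.
This gives the first of the bounds
\begin{equation}\label{Nbounds}
 |\cD_\zeta|\leq CL^{-2}\cN\quad(\zeta\in\mathcal Z),\qquad
 \sum_k\langle v,\na\phi_k\rangle_\rho^2\leq C(|P|^2+\cN).
\end{equation}
The second follows by subtracting $\na\phi_k(x_0)$ from $\na\phi_k$.

\begin{lemma}\label{Lem-J}
There are $\delta,c,C>0$, independent of $L$, such that
$\mathcal J(u)\geq c\,\cN(u)-C(1+E(u)_+)$ for all $u\in\mathbb S$ with $\mathfrak d(u)\leq2\delta$.
\end{lemma}

{\bf Proof.}
Let $\delta\leq M/1000$. Constants that depend on $\delta$ are written $C_\delta$.
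By H\"older's and the Gagliardo--Nirenberg inequalities, $\Phi_{y,\ell}\leq C(\ell\|\na u\|)^{4/p}$.
So only scales $\ell\geq c/\|\na u\|$ contribute to $\mathcal J$, and for these $|\ell^2\cD_{y,\ell}|\leq C\|\na u\|^2$.
By \eqref{Fbound}, for any $\ell_0\leq1$ the scales $\ell\leq\ell_0$ contribute at most $C\ell_0^2\|\na u\|^2$ in absolute value.
Since also $\cN\leq1+C\|\na u\|^2$, the claim holds whenever $\|\na u\|^2\leq C_\delta(1+E_+)$.

By Lemma \ref{Lem-HK} and scaling, there is $\Lambda=\Lambda(\delta)$ with the following property.
If $E\leq\Lambda^{-1}\|\na u\|^2$, then some ball $B=B(x_0,r)$ with $r=\Lambda/\|\na u\|$ carries mass at least $M-\delta$.
By the first paragraph, we may assume that this is the case and that $\ell_0:=40\sqrt d\,r\leq\frac12$.
The scales $\ell\leq\ell_0$ then contribute at most $C_\delta$.

A ball of radius at most $2d$ that is not contained in $B(0,10L)$ lies in one of the balls $B(b,L/2)$.
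Its mass is therefore at most $3\delta$.
Hence $B\subset B(0,10L)$, the mass of $B$ is at most $M+2\delta$, and that of $B(0,10L)\setminus B$ is at most $3\delta$.
In particular,
\begin{equation}\label{small}
 \text{every ball of radius $2d$ carries mass at most $3\delta$ outside $B$.}
\end{equation}
Let $\ell\in[\ell_0,1]$. If $|y-x_0|>\ell/4$, then $\chi_{y,\ell}\leq\frac{63}{64}$ on $B$, so that
$$\Phi_{y,\ell}\leq\tfrac{63}{64}(M+2\delta)+3\delta<0.99M .$$
The same computation for $\chi_{0,L}$ shows that $|x_0|\leq L/4$.
If $|y-x_0|\leq\ell/40$, then $\Phi_{y,\ell}\geq\frac{399}{400}(M-\delta)\geq0.995M$.
Thus $\ell^{-d}\Theta'(\Phi_{y,\ell})\,dy$ is supported in $|y-x_0|\leq\ell/4$,
and its total mass lies between two positive constants.

Let $\cN_1$ and $\cN_2$ be the integrals of $\min(|x-x_0|,1)^2$ against $|\na u|^2$ and $|u|^p$.
If $g$ is one of these two densities and $\kappa>0$ is fixed, then
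$$\int_0^1\ell\int_{|x-x_0|>\kappa\ell}g\,dx\,d\ell=\frac12\int\min(|x-x_0|/\kappa,1)^2g\,dx$$
is comparable to the corresponding $\cN_i$, and the part $\ell\leq\ell_0$ is at most $C_\delta$.
Also $\int_0^1\ell^{-1}\int_{\ell/4<|x-x_0|<3\ell}|u|^2\,dx\,d\ell\leq M_0\log12$.
Integrating \eqref{Dlow}, we therefore get
\begin{equation}\label{J1}
 \mathcal J\geq c(|E|+\cN_1)-C\cN_2-C_\delta(1+E_+).
\end{equation}
The set $\{|x-x_0|>\ell/4\}$ is covered by the $2d$ half-spaces $\{\pm(x-x_0)_i>\ell/(4\sqrt d)\}$,
which avoid $B$ when $\ell\geq\ell_0$.
Tile each of them by unit cubes.
The Gagliardo--Nirenberg inequality on a cube and \eqref{small} give
$$\int_{|x-x_0|>\ell/4}|u|^p\leq C\delta^{2/d}\Big(M_0+\int_{|x-x_0|>\ell/(4\sqrt d)}|\na u|^2\Big).$$
Integration against $\ell\,d\ell$ yields $\cN_2\leq C\delta^{2/d}\cN_1+C_\delta$.
For small $\delta$, the lemma now follows from \eqref{J1}.
\eop

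{\bf Proof of Proposition \ref{Prop-regime}.}
We may assume that $T$ is small. For $e>0$, let
$$\mathcal O=\{u\in\mathbb S:\ \mathfrak d(u)<\delta,\ \|j\|_{L^1}<1,\ E(u)<-e\}.$$
The constants below do not depend on $T$, $L$ or $e$.

By \eqref{virial}, the stochastic Fubini theorem and the convexity of $\Theta$,
the drift of $\dot\cF=\frac d{dt}\cF(X)$ is at least $\mathcal J(X)$.
Small scales cause no difficulty here, since they do not contribute while $\|\na X\|$ is bounded.
The processes $P$ and $\dot\cF$ have bounded diffusion coefficients.
So does the $\ell^2$-valued process $(\dot\Phi_\zeta)_{\zeta\in\mathcal Z}$, because the supports have bounded overlap.
Outside an event of conditional probability $CT$, their martingale parts are thus bounded by one on $[0,T\wedge\tau)$.
If $\mathfrak n$ is the martingale part of $E$, then $e^{2\mathfrak n-2\langle\mathfrak n\rangle}$ is a positive local martingale.
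So $\mathfrak n\leq1+\langle\mathfrak n\rangle$ on $[0,\tau)$, outside an event of conditional probability $\exp(-2)$.
For small $T$, all these bounds hold with conditional probability at least $\frac12$.

Assume that they hold and that $X_0\in\mathcal O$. Put $A(t)=\int_0^t\cN(X)$.
Then $|P|\leq2$, and \eqref{d-E} and \eqref{Nbounds} give
\begin{equation}\label{Eup}
 E(t)\leq-e+C+CA(t).
\end{equation}
As long as $\mathfrak d(X)\leq2\delta$, Lemma \ref{Lem-J} yields, for small $T$,
$$\dot\cF(t)\geq-C+cA(t)-CT(1+A(t))\geq-C+\tfrac c2A(t).$$
Since $\cF$ is bounded, $\int_0^tA\leq C$.
By \eqref{virial} and \eqref{Nbounds}, $|\Phi_\zeta(t)-\Phi_\zeta(0)|\leq CT+CL^{-2}$ for all $\zeta\in\mathcal Z$.
We take $T$ small and $L$ large, so that this is less than $\delta$.
By continuity, $\mathfrak d(X)\leq2\delta$ then holds on all of $[0,T\wedge\tau)$.

Suppose that $\tau>T$. Since $A$ is nondecreasing, $A(T/2)\leq C/T$.
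By \eqref{Eup}, $E\leq-e+C/T$ on $[0,T/2]$, and so $A(T/2)\geq(e-C/T)T/2$.
These two bounds are incompatible for large $e$. Hence $\tau\leq T$.

Finally, let $0<\eta<\min(\delta,M_0-M)$.
Take nonnegative $g_1\in C_c^\infty(\R^d)$ with mass $M+\eta$ and negative energy,
and nonnegative $g_2\in C_c^\infty(\R^d\setminus\{0\})$ with mass $M_0-M-\eta$.
Then $R^{d/2}g_1(R\,\cdot)+R^{-d/2}g_2(\cdot/R)\in\mathcal O$ for large $R$.
\eop

\subsection{Reachable states}

Let $X_0\in\mathbb S$ be deterministic.
Let $\cS_t\subset\mathbb S$ be the support of the measure $\PP(t<\tau,\ X(t)\in\cdot\,)$, and put
$$\cR_T=\big\{\lim u_n:\ u_n\in\cS_{t_n},\ \limsup t_n\leq T\big\},\qquad T\geq0,$$
where limits are taken in $H^1$. These sets are closed, and $X_0\in\cR_0$.

\begin{proposition}\label{Prop-reach}
Under {\rm(H2)}, $\cR_0$ contains every nonnegative function in $\mathbb S$.
\end{proposition}

Several ideas in the proof come from bilinear control theory.
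The generation of phases is due to Duca and Nersesyan \cite{DN}.
Transport by phases and time contraction by dilations are due to Beauchard and Pozzoli \cite{BP1,BP2}.
Nersesyan \cite{N1,N2} justified transport in $H^s(\mathbb T^d)$, $s>d/2$, for polynomial nonlinearities,
and removed zeros on the circle.
Here we must handle arbitrary $H^1(\R^d)$ data, which may be unbounded and have vortices.

All singular limits below are instances of the equation
\begin{equation}\label{gen}
 \partial_tw=i\ve(\Delta w+f(w))-2b\cdot\na w-(\dv b)w-icw,
\end{equation}
with $\ve\in[0,1]$ and real coefficients $b\in C([0,T];C_b^3)$, $c\in C([0,T];C_b^1)$.
Solutions are understood in the class of Definition \ref{def}, or in $C([0,T];H^1)$ if $\ve=0$.

\begin{lemma}\label{Lem-stab}
Let $w$ solve \eqref{gen} on $[0,T]$, with either $\ve=0$ or $b=c=0$.
Let $w_n$ be maximal solutions with coefficients $(\ve_n,b_n,c_n)\to(\ve,b,c)$ and with $w_n(0)\to w(0)$ in $H^1$.
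Then $w_n$ exists on $[0,T]$ for large $n$, and $w_n\to w$ in $C([0,T];H^1)$.
\end{lemma}

The proof is given in the Appendix.

\medskip
{\bf Proof of Proposition \ref{Prop-reach}.}
Let $S(t)$ be the flow of the deterministic equation.
Call a map \emph{admissible} if, on its domain, it maps $\cR_T$ into $\cR_T$ for every $T\geq0$.
Compositions and pointwise $H^1$ limits of admissible maps are admissible.

{\it $(i)$ Following the noise.}
Let $u\in\cS_t$ and $\widetilde W(r)=W(t+r)-W(t)$.
By the rescaling transformation of \cite{BRZ16},
$e^{-i\widetilde W(r)}X(t+r)$ solves \eqref{gen} pathwise, with $\ve=1$, $b=\na\widetilde W$ and $c=|\na\widetilde W|^2$.
The process $\widetilde W$ is independent of $\mathscr F_t$.
If $\psi$ is a finite linear combination of the $\phi_k$, then by (H0),
$\widetilde W(r)$ stays arbitrarily close to $r\psi$ in $C_b^4$ on any bounded interval, with positive probability.

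Take $\psi=0$ and $X(t)$ close to $u$.
Lemma \ref{Lem-stab} gives $S(r)u\in\cS_{t+r}$ for all $r$ in the lifespan of $u$.
Hence $S(r)$ maps $\cR_T$ into $\cR_{T+r}$, and a diagonal argument shows that
\begin{equation}\label{principle}
 \lim_n\mathcal T_n'S(r_n)\mathcal T_n\ \text{ is admissible if $\mathcal T_n,\mathcal T_n'$ are admissible and $r_n\downarrow0$.}
\end{equation}
Next take $\widetilde W(r)$ within $1/n$ of $nr\psi$ on $[0,1/n]$, and rescale this interval to $[0,1]$.
The coefficients in \eqref{gen} then tend to zero, so $X(t+1/n)$ is close to $e^{i\psi}u$ by Lemma \ref{Lem-stab}.
Thus multiplication by $e^{i\psi}$ is admissible.

{\it $(ii)$ Phases.}
Let $\mathcal C'$ be the set of $\psi\in C_b^\infty$ such that $e^{i\kappa\psi}$ is admissible for all $\kappa\geq0$.
It is a convex cone, it contains $\pm\phi_k$, and it is closed under $\rightsquigarrow$ by dominated convergence.
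The function $e^{-i\psi/\sqrt\ve}S(\ve t)(e^{i\psi/\sqrt\ve}u)$ solves \eqref{gen}
with $b=\sqrt\ve\,\na\psi$ and $c=|\na\psi|^2$.
As $\ve\to0$, it tends to $e^{-it|\na\psi|^2}u$.
By \eqref{principle}, $\pm\psi\in\mathcal C'$ implies $-|\na\psi|^2\in\mathcal C'$.
So (H2) shows that $e^{i\psi}$ is admissible for every real $\psi\in C_b^\infty$.

{\it $(iii)$ Transport.}
For a diffeomorphism $\kappa$, define $\kappa_*u$ by $(\kappa_*u)\circ\kappa=(\det D\kappa)^{-1/2}u$.
Let $\psi\in C_c^\infty$ with $\|\na^2\psi\|_{L^\infty}<1$.
The equation $\partial_t\vartheta+|\na\vartheta|^2=0$, $\vartheta(0)=\psi$,
has a smooth compactly supported solution on $[0,\frac12]$, with characteristics $x+2t\na\psi(x)$.
The function $e^{-i\vartheta(t)/\ve}S(\ve t)(e^{i\psi/\ve}u)$ solves \eqref{gen} with $b=\na\vartheta$ and $c=0$.
As $\ve\to0$, its value at $t=\frac12$ tends to $({\rm id}+\na\psi)_*u$.
So $({\rm id}+\na\psi)_*$ is admissible.

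We may also take $\psi$ with small Hessian and bounded third derivatives,
by cutting it off at radius $R$ and letting $R\to\infty$.
Indeed, the resulting operators are uniformly bounded on $H^1$, and on each compactly supported function they are eventually constant in $R$.
By composition, $\kappa_*$ is admissible for every positive diagonal linear map $\kappa$.
When $d=1$, it is also admissible for every smooth $\kappa$ with $\kappa'>0$ and $\kappa'-1\in C_c^\infty$.
To see this, subdivide the isotopy $(1-t){\rm id}+t\kappa$.
Finally, conjugating $S(\ve^2t)$ by an isotropic dilation gives $S(t)$.
By \eqref{principle}, $S(t)$ is admissible for every $t\geq0$.

{\it $(iv)$ The linear flow when $d\geq2$.}
Let $A_\ve u=\ve^{-1/2}u(x_1/\ve,x')$. Then
$$\|e^{ir\Delta}A_\ve u\|^p_{L^p([0,\ve^2t]\times\R^d)}\leq Ct\,\ve^{2-\frac2d}\|u\|_{H^1}^p\to0 .$$
By the critical local theory \cite[Section 4.7]{C},
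$w(r)=S(r)A_\ve u$ exists on $[0,\ve^2t]$, and its $L^p_{r,x}$ norm tends to zero.
For $\partial\in\{1,\partial_1,\dots,\partial_d\}$ we have $|\partial f(w)|\leq C|w|^{4/d}|\partial w|$.
Strichartz estimates therefore give
$$\|\partial(w(r)-e^{ir\Delta}A_\ve u)\|\leq o(1)\,\|\partial A_\ve u\| .$$
Applying $A_\ve^{-1}$ changes both sides by the same factor.
Hence $A_\ve^{-1}S(\ve^2t)A_\ve u\to e^{it\partial_1^2}u$ in $H^1$.
Using each coordinate in turn, we see that $e^{it\Delta}$ is admissible for $t\geq0$.

To reverse time, let $u\in\cR_T$.
Let $\zeta$ be a cutoff equal to one on $B(0,1)$, and put $Z=\sum_n(1-\zeta(\cdot/R_n))$.
If $R_n$ increases fast enough, then $\na Z$ is bounded, $Z\to\infty$ at infinity, and $\int Z|u|^2<\infty$.
Write $\mathcal U_Z(t)=e^{it(\Delta-Z)}$.
For the partial sums $Z_n$ and for $\ve\to0$, we have
$$\mathcal U_{\ve Z_n}(t)\to\mathcal U_{\ve Z}(t),\qquad\mathcal U_{\ve Z}(t)\to e^{it\Delta}\qquad\text{strongly on }H^1 .$$
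Indeed, convergence on $L^2$ holds because $C_c^\infty$ is a common core.
It extends to $H^1$ by the formula
$\na\mathcal U_Z(t)=\mathcal U_Z(t)\na-i\int_0^t\mathcal U_Z(t-r)(\na Z)\,\mathcal U_Z(r)\,dr$.
By Trotter's formula, $\mathcal U_{\ve Z_n}(t)$ is admissible for $t\geq0$.
So $\mathcal U_{\ve Z}(t)u\in\cR_T$ for $t\geq0$.
Since $-\Delta+\ve Z$ has compact resolvent and $u$ lies in its form domain, this orbit is almost periodic in $H^1$.
It therefore lies in $\cR_T$ for all $t\in\R$.
Letting $\ve\to0$, we conclude that $e^{it\Delta}$ is admissible for all $t\in\R$.

{\it $(v)$ Conclusion when $d\geq2$.}
Let $\mathfrak g$ be the set of bounded operators $A$ on $H^1$ that are skew-symmetric in $L^2$
and for which $e^{tA}$ is admissible for all $t\in\R$.
By the Lie product formulas, $\mathfrak g$ is a real Lie algebra, and it is closed under strong limits of sequences.
The complex Lie algebra $\mathfrak h=\mathfrak g+i\mathfrak g$ thus contains $A$
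whenever $A_n\in\mathfrak h$, $A_n\to A$ and $A_n^*\to A^*$ strongly, with adjoints taken in $L^2$.
It is invariant under conjugation by $e^{it\Delta}$, and it contains $e^{i\xi\cdot x}$ by $(ii)$.

Let $\sigma_bu=u(\cdot+b)$. We have
$$e^{-it\Delta}e^{i\xi\cdot x}e^{it\Delta}=e^{it|\xi|^2}e^{i\xi\cdot x}\sigma_{2t\xi},\qquad
[\sigma_b,e^{i\xi\cdot x}]=(e^{i\xi\cdot b}-1)e^{i\xi\cdot x}\sigma_b .$$
The first identity, with $\xi=b/(2t)$ and $t\to\infty$, gives $\sigma_b\in\mathfrak h$.
The second gives $e^{i\xi\cdot x}\sigma_b\in\mathfrak h$ for a dense set of $(\xi,b)$, and hence for all.
An operator with Schwartz kernel is an integral of these operators against a Schwartz function, so it lies in $\mathfrak h$.
Consequently, any unitary map of a finite dimensional space of Schwartz functions,
extended by the identity on the orthogonal complement, is admissible.

Let $g\in\mathbb S$ be a Schwartz function that is not proportional to $X_0$,
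and let Schwartz functions $g_n$ tend to $X_0$ in $H^1$.
The $L^2$ projection of $X_0$ onto ${\rm span}(g,g_n)$ tends to $X_0$ in $H^1$.
Rotating this projection to a positive multiple of $g$ shows that $g\in\cR_0$.
Such $g$ are dense, so $\cR_0=\mathbb S$.

{\it $(vi)$ Removal of zeros when $d=1$.}
We claim that, for each $n$, the functions without zeros in $[-n,n]$ are dense in $\cR_0$.
Let $u\in\cR_0$. The nonlinearity is now a polynomial, so the flow is $C^1$ on $H^1$.
For real $\psi\in C_c^\infty$, let $w_\psi(t)$ be the derivative of $S(t)(e^{i\eta\psi}u)$ at $\eta=0$.
It solves a linear Schr\"odinger equation whose potentials are bounded in $L^1$, with datum $i\psi u$.
The dispersive estimate gives
$$\|w_\psi(t)-e^{it\Delta}(i\psi u)\|_{L^\infty}\leq C_u\int_0^t(t-r)^{-\frac12}\|w_\psi(r)\|_{L^\infty}dr .$$
For small $t$ it follows that $\|w_\psi(t)\|_{L^\infty}\leq t^{-1/2}\|\psi u\|_{L^1}$,
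and then that the left-hand side is at most $C_u\|\psi u\|_{L^1}$.
If $\psi$ is close enough to the Dirac mass at $y$, we thus have
$$(4\pi it)^{\frac12}w_\psi(t,x)=ie^{i(x-y)^2/(4t)}u(y)+O(\sqrt t),$$
with a constant independent of $x$ and $y$.
Let $y$ range over a fixed interval on which $u$ is close to a nonzero constant.
For small $t$ and for every $x$, the exponential takes all values on the unit circle.
So for each $x$, two choices of $\psi$ give $\R$-linearly independent values of $w_\psi(t,x)$.

Fix such a small $t$. By compactness, there are $\psi_1,\dots,\psi_m$ such that
$$F(\eta,\cdot)=S(t)\big(e^{i\sum_l\eta_l\psi_l}u\big)\in\cR_0$$
has a surjective differential $\partial_\eta F(0,x):\R^m\to\mathbb C$ for all $|x|\leq n+1$.
On a small cube around $\eta=0$, the set $\{\eta:|F(\eta,x)|<\ve\}$ then has measure at most $C\ve^2$, uniformly in these $x$.
By Fubini's theorem and Fatou's lemma, for almost every $\eta$ in the cube,
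$$\liminf_{\ve\to0}\ \ve^{-2}\,\big|\{|x|\leq n+1:\ |F(\eta,x)|<\ve\}\big|<\infty .$$
An $H^1$ function that vanishes at $x_0$ is $o(|x-x_0|^{1/2})$, so a zero in $[-n,n]$ would make this limit infinite.
As $t$ and $\eta$ are arbitrarily small, the claim follows.
These dense sets are open, so by Baire's theorem $\cR_0$ contains a function $u=e^{i\vartheta}|u|$ with no zeros.

Choose $\psi_n$ with $\psi_n(0)=\vartheta(0)$, $\psi_n'\in C_c^\infty$ and $\psi_n'\to\vartheta'$ in $L^2(|u|^2dx)$.
Then $e^{-i\psi_n}u\to|u|$ in $H^1$. So we may assume that $u>0$.

{\it $(vii)$ Conclusion when $d=1$.}
For positive $g\in\mathbb S$, let $m_g(x)=\int_{-\infty}^xg^2$ and $\varrho_g=g^2\circ m_g^{-1}$.
Then $\varrho_g\in H_0^1(0,M_0)$ and $\|\varrho_g'\|=2\|g'\|$.
Let $\zeta_n$ be piecewise linear cutoffs that equal one on $[2/n,M_0-2/n]$ and vanish outside $[1/n,M_0-1/n]$.
By Hardy's inequality, the positive functions $\varrho_n=\zeta_n\varrho_g+(1-\zeta_n)\varrho_u$ tend to $\varrho_g$ in $H_0^1$.
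Define $\kappa_n$ by $\kappa_n'=(\varrho_u/\varrho_n)\circ m_u$ and $\kappa_n(m_u^{-1}(M_0/2))=m_g^{-1}(M_0/2)$.
Then $\kappa_n'>0$, and $\kappa_n'-1\in H^1$ has compact support.
Mollifying $\kappa_n$ and using $(iii)$ gives $g_n=(\kappa_n)_*u\in\cR_0$.
By construction $\varrho_{g_n}=\varrho_n$.
So $g_n=g$ on intervals that exhaust $\R$, and $\|g_n\|_{H^1}\to\|g\|_{H^1}$.
Hence $g_n\to g$ in $H^1$, and $g\in\cR_0$.
Positive functions are dense among the nonnegative ones, which completes the proof.
\eop

\section{Proof of main results}\label{Sec-Proof}

{\bf Proof of Theorem \ref{Thm-main}.}
By Lemma \ref{Lem-point}, $\tau=\infty$ almost surely outside the $\mathscr F_0$-measurable event $\{X_0\in\Sigma,\ \|X_0\|^2=M\}$.
On this event, Propositions \ref{Prop-finite} and \ref{Prop-flat} show that blow-up has probability zero,
whether the order $n_*$ is finite or infinite.
\eop

{\bf Proof of Theorem \ref{Thm-converse}.}
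Clearly $(c)$ implies $(b)$.
Since (H2) implies (H1), Theorem \ref{Thm-main} shows that $(b)$ implies $(a)$.
Assume $(a)$, and let $\mathcal O$ be the set given by Proposition \ref{Prop-regime} for the mass $\|X_0\|^2$ and the time $T/3$.
By Proposition \ref{Prop-reach}, $\mathcal O$ meets $\cR_0$.
As $\mathcal O$ is open, it meets $\cS_{t_0}$ for some $t_0\leq T/3$.
So the event $\{t_0<\tau,\ X(t_0)\in\mathcal O\}$ has positive probability.
Conditionally on it, Proposition \ref{Prop-regime} applied to $X(t_0+\cdot)$ gives $\tau\leq2T/3$ with probability at least $\frac12$.
This proves $(c)$.
\eop

\section{Appendix}

{\bf Proof of Lemma \ref{Lem-stab}.}
Solutions to \eqref{gen} conserve their mass.
Integration by parts after mollification, as in \cite[Section 5.2]{SZ}, gives
\begin{equation}\label{Egen}
 \frac d{dt}E(w)=-\mathcal M_b(w)-\int\na c\cdot\operatorname{Im}(\bar w\na w).
\end{equation}
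Let $r_n=w_n-w$, and let $t_n\leq T$ be the largest time such that $\|r_n\|_{H^1}\leq1$ on $[0,t_n]$.
The functions $w_n(\cdot\wedge t_n)$ are bounded in $H^1$ and uniformly Lipschitz in $H^{-1}$.
By Rellich's theorem, any weak limit along a subsequence with $t_n\to t_*$
is an $L^\infty(0,t_*;H^1)$ solution of the limit equation.
Such solutions are unique.
For $\ve=0$ this follows from the conservation of the $L^2$ norm of differences,
and for $b=c=0$ it is Kato's theorem \cite[Section 4.2]{C}.
Hence $r_n\rightharpoonup0$ in $H^1$, uniformly on $[0,t_n]$.

Since $w([0,T])$ is compact in $H^1$, terms that are linear in $r_n$ tend to zero uniformly on $[0,t_n]$.
Conservation of mass then gives $r_n\to0$ in $L^2$, and so in $L^p$, uniformly on $[0,t_n]$.
Using \eqref{Egen} for $w_n$ and for $w$, we obtain
$$\tfrac12\|\na r_n(t)\|^2=E(w_n(t))-E(w(t))+o(1)\leq C\int_0^t\|\na r_n\|^2+o(1).$$
By Gronwall's inequality, $\sup_{t\leq t_n}\|r_n\|_{H^1}\to0$. In particular, $t_n=T$ for large $n$.
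\eop

{\bf A finite dimensional noise satisfying (H2).}
Let $\gamma=e^{-|x|^2}$, and let $\mathcal P_n$ be the space of real polynomials of degree at most $n$.
We claim that (H2) holds if the span of the $\phi_k$ contains $\mathcal P_5\gamma$ and $\mathcal P_{12}\gamma^2$.

Let $\mathcal A=\mathcal C\cap(-\mathcal C)$.
For $\phi\in\mathcal P_5\gamma$ and $\psi\in\mathcal A$, we have $|\na\phi|^2\in\mathcal A$ and
$$n^2|\na\phi|^2-|\na(n\phi\pm\psi/n)|^2\rightsquigarrow\mp2\na\phi\cdot\na\psi .$$
So $\na\phi\cdot\na\psi\in\mathcal A$.
Let $\mathcal A_2=\{g:\ g,\,x_1g,\,x_1^2g\in\mathcal A\}$. The identity
$$2\phi g=2\na(x_1\phi)\cdot\na(x_1g)-\na(x_1^2\phi)\cdot\na g-\na\phi\cdot\na(x_1^2g)$$
shows that $\phi g\in\mathcal A$ for $\phi\in\mathcal P_3\gamma$ and $g\in\mathcal A_2$.
Thus $\mathcal A_2$ contains $\mathcal P_1\gamma$ and is stable under multiplication by $\mathcal P_1\gamma$.
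Hence $\mathcal A$ contains all polynomials without constant term in $\iota=(\gamma,x_1\gamma,\dots,x_d\gamma)$.
Every $\psi\in C_c^\infty$ has the form $F\circ\iota$, where $F(y_0,y')=\zeta(y_0)\psi(y'/y_0)$
for a suitable $\zeta\in C_c^\infty(0,\infty)$.
Approximating $F$ in $C^1$ by polynomials on a ball that contains $\iota(\R^d)$ gives $\psi\in\mathcal A$.
Finally, every function in $C_b^\infty$ is a $\rightsquigarrow$-limit of functions in $C_c^\infty$.
\eop

\end{document}
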